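\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\trop}{trop}
\newcommand{\rnum}{r_{\mathrm{num}}}

\begin{document}
\title{A defect relation for divisors in arbitrary classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defects of a Zariski dense entire curve along effective
divisors in general position on a projective variety of dimension $n$ add up
to at most $n+r$, where $r$ is the rank of the divisors in the Picard group.
We also prove the analogue for rational points. Every smooth projective toric
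variety attains the bound.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An entire curve in a projective variety meets most divisors as often as the
First Main Theorem allows. A defect relation bounds the total shortfall. For
hyperplanes in general position in $\mathbb P^n$, Cartan \cite{Cartan} found
the bound $n+1$. Shiffman \cite{Shiffman} conjectured the same bound for
hypersurfaces. Ru \cite{Ru04,Ru09} proved this and extended it to projective
manifolds, for divisors which are multiples of a single ample class.

When the divisors lie in unrelated classes no bound can depend on the
dimension alone. The extreme case is understood: a curve which omits $n+r+1$
prime divisors, whose classes have rank $r$, is not Zariski dense \cite{NW}.
This leaves the problem of finding the corresponding defect relation. We solve
it under the following form of general position.

\begin{definition}\label{d_position}
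Let $X$ be a projective variety and let $D_1,\dots,D_q$ be non-zero effective
Cartier divisors. We say that they are in \textbf{general position with
weights} $a_1,\dots,a_q\geq 0$ if
\[
\sum_{i:\,Z\subset D_i}a_i\leq \codim Z
\]
for every irreducible closed subset $Z$ of $X$. If every weight is one we
simply say \textbf{general position}.

The \textbf{rank} $r$ of the divisors is the rank of the subgroup of $\Pic(X)$
which they generate. The \textbf{numerical rank} $\rnum\leq r$ is the rank of
this subgroup modulo numerical equivalence.
\end{definition}

The divisors may be reducible or non-reduced, and they need not meet.

Let $f\colon\mathbb C\to X$ be holomorphic with Zariski dense image. For an
effective divisor $D$ and a radius $t\geq 1$, let $m_f(t,D)\geq0$ and
$N_f(t,D)\geq 0$ be the proximity and counting functions, and let $T_f(t,D)$ be
their sum. The \textit{defect} is
\[
\delta_f(D)=\liminf_{t\to\infty}\frac{m_f(t,D)}{T_f(t,D)}.
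\]
If $T_f(t,D)$ does not tend to infinity we put $\delta_f(D)=0$.

\begin{theorem}\label{t_defect}
Let $X$ be a complex projective variety of dimension $n$ and let
$D_1,\dots,D_q$ be divisors of rank $r$ in general position with weights
$a_1,\dots,a_q$.

If $f\colon\mathbb C\to X$ is holomorphic with Zariski dense image then
\[
\sum_{i=1}^q a_i\,\delta_f(D_i)\leq n+r.
\]
If every $D_i$ is big then $r$ may be replaced by $\rnum$.
\end{theorem}

The first statement requires no positivity of the divisors and places no
restriction on the singularities of $X$. If $X$ is smooth and
$H^1(X,\mathcal O_X)=0$ then $r=\rnum$ is at most the Picard number.

Log canonical pairs are a natural source of weights. The defect of a
$\mathbb Q$-Cartier divisor is defined using any Cartier multiple.

\begin{corollary}\label{c_lc}
Let $X$ be a $\mathbb Q$-factorial complex projective variety of dimension $n$
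and let $(X,\sum a_iD_i)$ be a log canonical pair, where the $D_i$ are distinct
prime divisors spanning a subspace of dimension $r$ in $\Pic(X)_{\mathbb Q}$.

Then $\sum a_i\delta_f(D_i)\leq n+r$ for every Zariski dense entire curve $f$.
\end{corollary}

We deduce \eqref{t_defect} from a Second Main Theorem in which each divisor is
measured against its own characteristic function. The characteristic function
and the height of an ample divisor are always normalised to be non-negative.

\begin{theorem}\label{t_smt}
Let $X$, $D_i$, $a_i$ and $f$ be as in \eqref{t_defect}. Let $H$ be an ample
divisor and let $\epsilon>0$.

Then there is a constant $C>0$ such that
\begin{align*}
\sum_{i=1}^q \frac{a_i\,m_f(t,D_i)}{T_f(t,D_i)+C}&\leq n+r+\epsilon,\\
\sum_{i=1}^q \frac{a_i\,m_f(t,D_i)}{T_f(t,D_i)+\epsilon T_f(t,H)+C}
 &\leq n+\rnum+\epsilon
\end{align*}
for all $t\geq1$ outside a set of finite Lebesgue measure.
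\end{theorem}

The same proof gives a version of the Subspace Theorem with several heights.

\begin{theorem}\label{t_arithmetic}
Let $k$ be a number field and let $S$ be a finite set of places containing the
archimedean ones. Let $X$ be a projective variety of dimension $n$ over $k$ and
let $D_1,\dots,D_q$ be divisors in general position with weights
$a_1,\dots,a_q$. Let $H$ be an ample divisor and let $\epsilon>0$.

Then there is a constant $C>0$ such that
\begin{align*}
\sum_{i=1}^q \frac{a_i\,m_S(P,D_i)}{h_{D_i}(P)+C}&\leq n+r+\epsilon,\\
\sum_{i=1}^q \frac{a_i\,m_S(P,D_i)}{h_{D_i}(P)+\epsilon h_H(P)+C}
 &\leq n+\rnum+\epsilon
\end{align*}
for all $P\in X(k)$ outside a proper closed subset.
\end{theorem}

Here $h_D=m_S(\cdot,D)+N_S(\cdot,D)$ is the decomposition of the height into
the contributions of the places inside and outside $S$. In particular, points
which are only approximately integral are already degenerate:

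\begin{corollary}\label{c_integral}
Let $k$, $S$ and $X$ be as in \eqref{t_arithmetic} and let $D_1,\dots,D_q$ be
big divisors in general position.

If $0\leq\gamma<1-(n+\rnum)/q$ then the points $P\in X(k)$, not on any $D_i$,
such that $N_S(P,D_i)\leq\gamma\, h_{D_i}(P)$ for every $i$ are not Zariski
dense.
\end{corollary}

For multiples of one ample class in general position, \eqref{t_arithmetic} is
due to Corvaja and Zannier \cite{CZThue} on projective space and to Evertse and
Ferretti \cite{EF} in general, and \eqref{t_smt} is due to Ru \cite{Ru04,Ru09}.
Levin \cite{Levin14} replaced linear by numerical equivalence. Weights go back
to Nochka. The condition in \eqref{d_position} is that of Heier and Levin
\cite{HL25}, and it refines Quang's distributive constant \cite{Quang}. See
\cite{NC} for recent work on Nochka's theorem for proportional divisors.

Divisors which are not proportional are treated in
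\cite{CZSurfaces,Levin09,Autissier,RV,HL21,HL25}. The strongest general
inequalities there bound a combination $\sum c_i\,m_f(t,D_i)$ by the
characteristic function of one auxiliary line bundle. In the theorem of Ru and
Vojta \cite{RV} the $c_i$ are asymptotic average orders of vanishing, and in
\cite{HL21,HL25} they are given by Seshadri constants. These constants have to
be estimated for the divisors at hand. This leads to quasi-hyperbolicity of the
complement of $2n$ ample divisors \cite{Autissier}, and of somewhat more than
$r(n+1)$ divisors suitably spread over a cone with $r$ nef generators
\cite{HL20}. The threshold $n+r$ was known for integral points, by Vojta
\cite[2.4.1]{Vojta87}, \cite[0.3]{Vojta96}, and for curves which omit the
divisors, by Noguchi and Winkelmann \cite{NW}. Those theorems need no general
position, but their proofs map the complement of the divisors to a semi-abelian
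variety and do not give a bound of this size for the sum of the defects. To our
knowledge the bound in \eqref{t_defect} is new for every $r\geq 2$.

The constant cannot be improved:

\begin{example}\label{e_toric}
The invariant prime divisors of a smooth projective toric variety are in
general position, and there are $n+r$ of them. In \S\ref{s_example} we write
down a Zariski dense entire curve for which each has defect one. Blowing up
fixed points on a toric surface gives arbitrarily large defect sums with $n=2$.
\end{example}

We do not classify the cases of equality, and we do not claim that $n+r$ is
optimal for $r\geq2$ when all of the divisors are ample. Both hypotheses of
\eqref{t_defect} are needed:

\begin{example}\label{e_weights}
Let $f(z)=(e^z,ze^z)\in\mathbb A^2\subset\mathbb P^2$. Take $p\geq 2$ lines
through the origin, together with the line at infinity. Each has defect one, so
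the defects add up to $p+1$. These lines are in general position with weights
$2/p,\dots,2/p,1$, and the weighted sum is exactly $3=n+r$.
\end{example}

\begin{example}\label{e_dense}
A diagonal of a complete quadrilateral in $\mathbb P^2$ meets the four sides in
only two points. It therefore contains a non-constant entire curve which omits
four lines in general position.
\end{example}

We now outline the proof. Let $x_i$ be the section which defines $D_i$. These
sections generate a ring $R$, graded by a lattice of rank $r$, and
$\dim R\leq n+r$. This device, which exhibits $n+r$ as the dimension of a
multigraded ring on which the divisors become functions, is used in \cite{BMSZ}
to prove Shokurov's inequality $\sum a_i\leq n+r$ for log canonical pairs with
nef anti-log canonical class.

Suppose first that the heights of the $D_i$ are asymptotically proportional to
positive numbers $d_i$. Give $x_i$ degree $d_i$ and let $V$ be the part of $R$
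of degree at most $\tau$. This is a sum of linear systems belonging to many
different line bundles. If $\beta=\dim R$ then $\dim V$ grows like
$\tau^\beta$. So the average degree of an element of $V$ is about
$\beta\tau/(\beta+1)$, and the average power of $x_i$ which divides it is about
$\tau/((\beta+1)d_i)$. We apply the theorem of Cartan or of Schmidt to each
linear system and add the results. The factor $\tau/(\beta+1)$ cancels and
leaves the constant $\beta$. In effect we average the inequalities of \cite{RV}
over a range of line bundles dictated by the heights. The individual constants
are out of reach, but their average depends only on the growth of $R$.

There are two difficulties. The first is to combine the contributions of
divisors which meet. We use the filtration method of Corvaja and Zannier and a
form of Autissier's concavity theorem \cite{Autissier}, which we prove for
systems of parameters rather than regular sequences, cf.\ \eqref{l_parameters}.
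To allow weights we replace the divisors by general linear combinations, as in
\cite{Quang}, and sum by parts, as in \cite{HL25}. Sections of different line
bundles cannot be added on $X$, but they can be added in $R$. This is done in
\S\ref{s_monomials}, and the passage to heights is in \S\ref{s_heights}.

The second difficulty is that the heights may have different orders of growth.
An error which is negligible for one divisor may then swamp another. We treat
each order of growth separately, using the sections of slower growth as
coefficients, much as in Steinmetz's treatment of moving targets
\cite{Steinmetz}. Each order of growth contributes at most the amount by which
it raises the dimension of the ring, and these amounts add up to at most $n+r$.
This is done in \S\ref{s_growth}.

\section{Preliminaries}

\subsection{Notation and conventions}

The field $k$ is either $\mathbb C$ or a number field. Varieties are
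geometrically integral, and $X$ is projective of dimension $n\geq 1$. Divisors
are Cartier. Until the end of \S\ref{s_growth} we fix $D_1,\dots,D_q$ in
general position with weights $a_1,\dots,a_q$. Taking $Z$ to be a component of
$D_i$ in \eqref{d_position} shows that $a_i\leq1$.

A \textit{valuation of $X$} is a real valuation $\nu$ of $k(X)$ which is
trivial on $k$. It has a centre $\xi\in X$. If $D$ is an effective divisor then
$\nu(D)$ is the value of a local equation of $D$ at $\xi$. If $s$ is a non-zero
section of a line bundle then $\nu(s)$ is the value of its divisor.

\subsection{Heights}

We treat the analytic and the arithmetic case together. In the analytic case we
fix a Zariski dense curve $f$, and $S$ consists of the usual absolute value on
$k=k_v=\mathbb C$. A \textit{sample} is a radius $t\geq1$, and a set of samples
is \textit{small} if it is contained in a set of finite measure. In the
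arithmetic case a sample is a point $P\in X(k)$, and a set of samples is small
if it is not Zariski dense. In both cases a finite union of small sets is
small.

Given functions $\lambda_v$ on $X(k_v)$, $v\in S$, we define a function of the
sample by
\[
\langle\lambda\rangle(t)=\int_0^{2\pi}\lambda\bigl(f(te^{\sqrt{-1}\theta})\bigr)
\frac{d\theta}{2\pi},
\qquad\text{respectively}\qquad
\langle\lambda\rangle(P)=\sum_{v\in S}\lambda_v(P).
\]
For each effective divisor $D$ we choose a non-negative Weil function
$\lambda_D$. Locally, $\lambda_{D,v}$ differs from $-\log|\phi|_v$ by a bounded
function, where $\phi$ is an equation of $D$. We write $\lambda_s$ for the Weil
function of the divisor of a section $s$. We put $m_D=\langle\lambda_D\rangle$
and we let $h_D$ be the sum of $m_D$ and the counting function. Thus
\[
0\leq m_D\leq h_D,
\]
and $h_D(t)=T_f(t,D)$ in the analytic case. By the First Main Theorem
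$h_D=h_L+O(1)$, where $h_L$ is the height, or characteristic function, of
$L=\mathcal O_X(D)$. Up to $O(1)$ the function $h_L$ is additive in $L$, and it
is bounded below if $L$ is ample.

We use the theorems of Cartan and Schmidt in the following form
\cite[\S2]{RV}.

\begin{theorem}\label{t_subspace}
Let $L$ be a line bundle on $X$, let $V\subset H^0(X,L)$ be a non-zero subspace
and let $\mathcal B$ be a finite set of bases of $V$.

If $\eta>0$ then, outside a small set,
\[
\Bigl\langle\max_{B\in\mathcal B}\sum_{s\in B}\lambda_s\Bigr\rangle
\leq(\dim V+\eta)\,h_L+O(1).
\]
\end{theorem}

In the analytic case the error term in \cite{RV} is
$O(\log^+h_L)+o(\log t)$. If $\dim V\geq2$ this is at most $\eta h_L+O(1)$.
Indeed the ratio of two independent sections pulls back to a non-constant
meromorphic function, so that $\log t\leq h_L+O(1)$. If $\dim V=1$ then
\eqref{t_subspace} follows from the First Main Theorem.

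\subsection{Filtrations}

Let $V$ be a finite dimensional vector space over $k$. An \textit{order
function} is a map $\omega\colon V\to[0,\infty]$, infinite exactly at zero,
such that $\omega(cs)=\omega(s)$ for $c\in k^*$ and
$\omega(s+s')\geq\min(\omega(s),\omega(s'))$. Put
\[
W(V,\omega)=\int_0^\infty\dim\{\,s\in V\mid\omega(s)>u\,\}\,du .
\]
For every basis $B$ we have $\sum_{s\in B}\omega(s)\leq W(V,\omega)$. Equality
holds if $B$ is \textit{adapted} to $\omega$, that is, if each subspace in the
integrand is spanned by a subset of $B$.

\begin{lemma}\label{l_add}
If $\omega\geq\omega'+\omega''$, where $\omega$, $\omega'$ and $\omega''$ are
order functions, then $W(V,\omega)\geq W(V,\omega')+W(V,\omega'')$.
\end{lemma}
\begin{proof}
Any two flags in $V$ have a common adapted basis \cite[3.2]{CZSurfaces}. Sum
the inequality over a basis adapted to both $\omega'$ and $\omega''$.
\end{proof}

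\begin{lemma}\label{l_parameters}
Let $(A,\mathfrak m)$ be a local domain essentially of finite type over $k$.
Let $\nu$ be a real valuation of its fraction field which is non-negative on
$A$ and positive on $\mathfrak m$. Let $y_1,\dots,y_p$ be part of a system of
parameters.

If $V\subset A$ is a finite dimensional $k$-subspace then
\[
W(V,\nu)\geq\sum_{l=1}^p\nu(y_l)\sum_{j\geq1}\dim(V\cap y_l^jA).
\]
\end{lemma}
\begin{proof}
We may assume that $p\geq1$. As $\mathfrak m$ is finitely generated, $\nu$ has
a positive lower bound on $\mathfrak m$. So $\nu$ extends by continuity to the
completion $\hat A$, with values in $[0,\infty]$. The elements of infinite
value form a prime ideal. Choose a minimal prime $\mathfrak p$ inside it and
put $B=\hat A/\mathfrak p$. Then $\nu$ descends to $B$, and $A\to B$ is
injective.

Since $A$ is a universally catenary domain, $\hat A$ is equidimensional
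\cite[31.7]{Matsumura}. Hence $\dim B=\dim A=d$, say. Extend $y_1,\dots,y_p$ to
a system of parameters $y_1,\dots,y_d$. By Cohen's structure theorem $B$ is
finite over a power series ring $B_0=\kappa[[y_1,\dots,y_d]]\subset B$, where
$\kappa$ is a coefficient field.

For $w\in\mathbb R_{\geq0}^p$ let $\mu_w$ be the valuation of $B_0$ given by
\[
\mu_w\Bigl(\sum c_\alpha y^\alpha\Bigr)
=\min\{\,w_1\alpha_1+\dots+w_p\alpha_p\mid c_\alpha\neq0\,\}.
\]
Let $\omega_w$ be the minimum of the finitely many extensions of $\mu_w$ to the
fraction field of $B$. These extensions are non-negative on $B$, since $B$ is
integral over $B_0$. Thus $\omega_w$ restricts to an order function on $V$.

Let $s\in B$ be non-zero. As $B_0$ is normal, the minimal polynomial
$Y^m+c_1Y^{m-1}+\dots+c_m$ of $s$ has coefficients in $B_0$. Its Newton polygon
gives
\[
\omega_w(s)=\min_j\frac{\mu_w(c_j)}{j}.
\]
Since $\mu_{w+w'}\geq\mu_w+\mu_{w'}$, it follows that
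$\omega_{w+w'}\geq\omega_w+\omega_{w'}$.

Now take $w=(\nu(y_1),\dots,\nu(y_p))$. By continuity $\nu\geq\mu_w$ on $B_0$.
If $0\neq s\in V$ then the equation $s^m=-\sum c_js^{m-j}$ shows that
$j\nu(s)\geq\nu(c_j)$ for some $j$. Hence $\nu\geq\omega_w$ on $V$. Write
$w=\sum w^{(l)}$, where $w^{(l)}$ is supported in the $l$th coordinate.
Repeated use of \eqref{l_add} gives
\[
W(V,\nu)\geq W(V,\omega_w)\geq\sum_{l=1}^pW(V,\omega_{w^{(l)}}).
\]
Finally $\omega_{w^{(l)}}\geq jw_l$ on $y_l^jA$, so that
$W(V,\omega_{w^{(l)}})\geq w_l\sum_{j\geq 1}\dim(V\cap y_l^jA)$.
\end{proof}

\subsection{The ring generated by the divisors}\label{s_ring}

Let $\Gamma\subset\Pic(X)$ be the subgroup generated by the classes $\chi_i$ of
the $D_i$. Replacing every $D_i$ by the same positive multiple changes neither
the hypotheses nor the conclusions of our theorems. So we may assume that
$\Gamma$ is free of rank $r$.

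Choose divisors $L_\chi$ of class $\chi\in\Gamma$, depending additively on
$\chi$, and write $D_i=L_{\chi_i}+(\phi_i)$ with $\phi_i\in k(X)$. Let
$k(X)[\Gamma]$ be the group algebra, with basis $[\chi]$, and put
\[
x_i=\phi_i\,[\chi_i],\qquad R_J=k[x_i\mid i\in J]\subset k(X)[\Gamma]
\]
for $J\subset\{1,\dots,q\}$. We write $R$ for $R_{\{1,\dots,q\}}$. These are
finitely generated domains, and by comparing transcendence degrees we get
\[
\dim R_J\leq\dim R\leq n+r .
\]

The ring $R$ is graded by $\Gamma$, and its part of degree $\chi$ is a subspace
of $H^0(X,\mathcal O_X(L_\chi))$. The monomial $x^b=\prod x_i^{b_i}$ is a
section with divisor $\sum b_iD_i$. If $V=\bigoplus V_\chi$ is a finite
dimensional graded subspace of $R$ and $\nu$ is a valuation of $X$, we put
\[
W(V,\nu)=\sum_\chi W(V_\chi,\nu).
\]

\section{Spaces of monomials}\label{s_monomials}

\begin{proposition}\label{p_monomials}
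Let $J=I\sqcup I'\subset\{1,\dots,q\}$, where $I$ is non-empty, and let
$\beta=\dim R_J-\dim R_{I'}$. Let $d_i>0$, $i\in I$, and $0<\epsilon<1$ be real
numbers. For $b\in\mathbb N^J$ put $d\cdot b=\sum_{i\in I}d_ib_i$.

Then there are a real number $G>0$ and a finite set $\Omega\subset\mathbb N^J$,
such that the monomials $x^b$, $b\in\Omega$, are linearly independent and
\begin{enumerate}
\item $\displaystyle\sum_{b\in\Omega}d\cdot b\leq(\beta+\epsilon)\,G$;
\item if $V$ is their span then, for every valuation $\nu$ of $X$,
\[
W(V,\nu)\geq(1-\epsilon)\,G\sum_{i\in I}\frac{a_i\,\nu(D_i)}{d_i}.
\]
\end{enumerate}
\end{proposition}

\begin{lemma}\label{l_combinations}
Let $I\subset\{1,\dots,q\}$, let $e_i$, $i\in I$, be positive integers and let
$\nu$ be a valuation of $X$.

Then there are a local domain $A\supset R$, a valuation $\tilde\nu$ and
elements $y_1,\dots,y_p$, satisfying the hypotheses of \eqref{l_parameters},
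such that
\begin{enumerate}
\item $W(V,\tilde\nu)=W(V,\nu)$ for every finite dimensional graded subspace
$V\subset R$;
\item each $y_l$ is a $k$-linear combination of the $x_i^{e_i}$, $i\in I$;
\item $\sum_l\tilde\nu(y_l)\geq\sum_{i\in I}a_ie_i\,\nu(D_i)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\xi$ be the centre of $\nu$ and let $\mathcal O=\mathcal O_{X,\xi}$. Choose
local equations $\psi_\chi$ of $L_\chi$ at $\xi$, depending multiplicatively on
$\chi$, and put $z^\chi=\psi_\chi^{-1}[\chi]$. A non-zero element of $R$ of
degree $\chi$ is the product of $z^\chi$ and a local equation of its divisor.
So $R$ is contained in the Laurent polynomial ring
$\bigoplus_\chi\mathcal Oz^\chi$. Let $A$ be the localisation of this ring at
the prime ideal generated by $\mathfrak m_\xi$, and let
\[
\tilde\nu\Bigl(\sum \varphi_\chi z^\chi\Bigr)=\min_\chi\nu(\varphi_\chi)
\]
be the Gauss extension of $\nu$. It is non-negative on $A$ and positive on the
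maximal ideal, and (1) is immediate.

The indices $i\in I$ with $\nu(D_i)>0$ are those with $\xi\in D_i$. If there
are none we take $p=0$. Otherwise label them $1,\dots,\ell$, so that the
numbers $w_i=e_i\nu(D_i)$ satisfy $w_1\geq\dots\geq w_\ell>0$. Let $c_j$ be the
height of the ideal
\[
\mathfrak a_j=(x_1^{e_1},\dots,x_j^{e_j})\subset A .
\]
Up to a unit $x_i$ is a local equation of $D_i$, and $\mathcal O\to A$ is
faithfully flat. So $c_j$ is the smallest codimension of a component of
$D_1\cap\dots\cap D_j$ through $\xi$. By \eqref{d_position},
\[
c_j\geq a_1+\dots+a_j .
\]

Let $p=c_\ell$. For $1\leq l\leq p$ let $j(l)$ be the least $j$ such that
$c_j\geq l$. Suppose that we have chosen $y_1,\dots,y_{l-1}$. The minimal
primes of the ideal they generate have height at most $l-1$, so none contains
$\mathfrak a_{j(l)}$. As $k$ is infinite, we may choose a $k$-linear
combination $y_l$ of the $x_i^{e_i}$, $i\leq j(l)$, which lies in none of these
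primes. Then $y_1,\dots,y_p$ is part of a system of parameters, (2) holds, and
$\tilde\nu(y_l)\geq w_{j(l)}$. Putting $c_0=0$ and $w_{\ell+1}=0$, we get
\[
\sum_l\tilde\nu(y_l)\geq\sum_j(c_j-c_{j-1})w_j
=\sum_jc_j(w_j-w_{j+1})\geq\sum_ja_jw_j ,
\]
which is (3).
\end{proof}

\begin{proof}[Proof of \eqref{p_monomials}]
Choose a real number $e$ such that $d_i\leq\epsilon e/2$ for all $i\in I$, and
let $e_i=\lfloor e/d_i\rfloor$. Then
\[
(1-\epsilon/2)\,e\leq e_id_i\leq e .
\]
Put $\tau_0=2e(\beta+1+\epsilon)/\epsilon$, and let $\rho>\tau_0$ be a large
integer. For $u\in\mathbb R$ let $F_u\subset R_J$ be the span of the monomials
$x^b$ such that
\[
d\cdot b\leq u\qquad\text{and}\qquad\sum_{i\in I'}b_i\leq\rho .
\]
Let $g(u)=\dim F_u$ and $G(u)=\int_0^ug$. The function $g$ is a non-decreasing
step function which vanishes for $u<0$.

The space $F_0$ consists of the polynomials of degree at most $\rho$ in the
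generators of $R_{I'}$, and $F_\rho$ consists of polynomials of degree
$O(\rho)$ in the generators of $R_J$. Hence
\[
g(0)\geq c\,\rho^{\dim R_{I'}}\qquad\text{and}\qquad
g(\rho)\leq c'\rho^{\dim R_J},
\]
where $c$ and $c'$ are positive and independent of $\rho$.

We claim that if $\rho$ is large enough then there is a number
$\tau\in[\tau_0,\rho]$ such that
\[
\tau g(\tau)\leq(\beta+1+\epsilon)\,G(\tau).\tag{$*$}
\]
If not, then we may integrate the inequality
$g(u)/G(u)>(\beta+1+\epsilon)/u$ from $\tau_0$ to $\rho$, to get
\[
c'\rho^{\dim R_J+1}\geq G(\rho)\geq
G(\tau_0)\Bigl(\frac{\rho}{\tau_0}\Bigr)^{\beta+1+\epsilon}
\geq c\,\tau_0^{-\beta-\epsilon}\rho^{\dim R_J+1+\epsilon}.
\]
This is false for large $\rho$, which proves the claim.

Fix such $\rho$ and $\tau$, and put $V=F_\tau$ and $G=G(\tau)$. Choose a basis
of $F_0$ consisting of monomials from its spanning set, and extend it in the
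same way at each jump of $g$ in $(0,\tau]$. This gives a basis $x^b$,
$b\in\Omega$, of $V$, such that exactly $g(u)$ elements of $\Omega$ satisfy
$d\cdot b\leq u$, for $0\leq u\leq\tau$. By $(*)$,
\[
\sum_{b\in\Omega}d\cdot b=\int_0^\tau\bigl(g(\tau)-g(u)\bigr)\,du
=\tau g(\tau)-G\leq(\beta+\epsilon)\,G ,
\]
which proves (1).

Let $\nu$ be a valuation of $X$, and take $A$, $\tilde\nu$ and $y_1,\dots,y_p$
from \eqref{l_combinations}. As $e_id_i\leq e$, multiplication by $y_l$ maps
$F_u$ injectively into $F_{u+e}$. So $y_l^jF_{\tau-je}\subset V\cap y_l^jA$,
and
\[
\sum_{j\geq1}\dim(V\cap y_l^jA)\geq\sum_{j\geq1}g(\tau-je)
\geq\frac{G(\tau-e)}{e}\geq\frac{G-eg(\tau)}{e}.
\]
By $(*)$ and the choice of $\tau_0$ we have $eg(\tau)\leq\epsilon G/2$. Now
\eqref{l_parameters} and \eqref{l_combinations} give
\[
W(V,\nu)\geq\Bigl(1-\frac\epsilon2\Bigr)\frac Ge\sum_{i\in I}a_ie_i\nu(D_i)
\geq\Bigl(1-\frac\epsilon2\Bigr)^2G\sum_{i\in I}\frac{a_i\nu(D_i)}{d_i},
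\]
and (2) follows.
\end{proof}

\section{From valuations to heights}\label{s_heights}

\begin{proposition}\label{p_heights}
Let $J\subset\{1,\dots,q\}$ and let $\Omega\subset\mathbb N^J$ be a finite set
such that the monomials $x^b$, $b\in\Omega$, are linearly independent. Let $V$
be their span. Suppose that $\sigma_i\geq0$, $i\in J$, are real numbers such
that
\[
W(V,\nu)\geq\sum_{i\in J}\sigma_i\,\nu(D_i)
\]
for every valuation $\nu$ of $X$.

If $\eta>0$ then, outside a small set,
\[
\sum_{i\in J}\sigma_i\,m_{D_i}\leq\sum_{b\in\Omega}\sum_{i\in J}b_i\,h_{D_i}
+\eta\sum_{i\in J}h_{D_i}+O(1).
\]
\end{proposition}

\begin{lemma}\label{l_local}
With the hypotheses of \eqref{p_heights}, let $v\in S$ and $\eta>0$.

Then there are a dense open subset $U\subset X$ and a finite set $\mathcal B$
of bases of $V$, consisting of homogeneous elements, such that on $U(k_v)$
\[
\max_{B\in\mathcal B}\sum_{s\in B}\lambda_{s,v}
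\geq\sum_{i\in J}(\sigma_i-\eta)\,\lambda_{D_i,v}-O(1).
\]
\end{lemma}
\begin{proof}
Let $\pi\colon Y\to X$ be a projective resolution, defined over $k$, such that
the support $E$ of $\pi^*\sum_{i\in J}D_i$ has simple normal crossings. Let $U$
be a dense open subset, disjoint from the $D_i$, over which $\pi$ is an
isomorphism. As $Y(k_v)$ is compact, it suffices to find $\mathcal B$ which
works for the points of $U(k_v)$ near a given point $Q\in Y(k_v)$.

Let $\xi\in Y$ be the image of $Q$, a point of the $k$-scheme $Y$. Elements of
$\mathcal O_{Y,\xi}$ define continuous functions near $Q$. Let $z_1,\dots,z_c$
be local equations of the components of $E$ through $\xi$. They are part of a
regular system of parameters of $\mathcal O_{Y,\xi}$. For $i\in J$ the divisor
$\pi^*D_i$ has local equation $z^{\gamma_i}$, for some
$\gamma_i\in\mathbb N^c$, and every $z_l$ occurs in one of these monomials.
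Write $|\cdot|$ for the sum of the coordinates of a vector, and fix a positive
integer $M$ such that $\sum\sigma_i|\gamma_i|\leq\eta M$.

For $w\in\{0,1,\dots,M\}^c$ let $\nu_w$ be the monomial valuation with
$\nu_w(z_l)=w_l$. Thus $\nu_w(\varphi)\geq j$, for
$\varphi\in\mathcal O_{Y,\xi}$, if and only if $\varphi$ lies in the ideal
generated by the $z^\alpha$ with $w\cdot\alpha\geq j$. In particular
$\nu_w(D_i)=w\cdot\gamma_i$. Let $B_w$ be a union of bases of the spaces
$V_\chi$ adapted to $\nu_w$. By hypothesis
\[
\sum_{s\in B_w}\nu_w(s)=W(V,\nu_w)\geq\sum_{i\in J}\sigma_i\,w\cdot\gamma_i .
\]
Let $\mathcal B$ be the set of these bases.

Let $P\in U(k_v)$ be close to $Q$, and put $u_l=-\log|z_l(P)|_v\geq0$. Then
\[
\lambda_{D_i,v}(P)=u\cdot\gamma_i+O(1)\qquad\text{and}\qquad
|u|\leq\sum_{i\in J}\lambda_{D_i,v}(P)+O(1).
\]
Let $\vartheta=|u|/M$. Choose $w\in\{0,\dots,M\}^c$ such that
$\vartheta w_l\leq u_l\leq\vartheta(w_l+1)$ for all $l$. A local equation of
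$s\in B_w$ is a finite sum $\sum\varphi_\alpha z^\alpha$, where
$\varphi_\alpha\in\mathcal O_{Y,\xi}$ and $w\cdot\alpha\geq\nu_w(s)$. Only
finitely many functions $\varphi_\alpha$ occur as $w$ and $s$ vary, and they
are bounded near $Q$. Hence
$\lambda_{s,v}(P)\geq\vartheta\,\nu_w(s)-O(1)$, with a constant independent of
$P$. Therefore
\begin{align*}
\sum_{s\in B_w}\lambda_{s,v}(P)
&\geq\sum_{i\in J}\sigma_i\,\vartheta w\cdot\gamma_i-O(1)\\
&\geq\sum_{i\in J}\sigma_i\,u\cdot\gamma_i
 -\frac{|u|}{M}\sum_{i\in J}\sigma_i|\gamma_i|-O(1)\\
&\geq\sum_{i\in J}(\sigma_i-\eta)\,\lambda_{D_i,v}(P)-O(1).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of \eqref{p_heights}]
Let $\eta'>0$. Apply \eqref{l_local} with $\eta'$ at every $v\in S$, and let
$\mathcal B_\chi$ be the finite set of bases of $V_\chi$ which occur. In the
analytic case $f^{-1}(X\setminus U)$ is discrete and does not affect the
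integrals. Summing over those $\chi$ with $V_\chi\neq0$, and using
\eqref{t_subspace}, we get
\begin{align*}
\sum_{i\in J}(\sigma_i-\eta')\,m_{D_i}
&\leq\sum_\chi\Bigl\langle\max_{B\in\mathcal B_\chi}\sum_{s\in B}\lambda_s
 \Bigr\rangle+O(1)\\
&\leq\sum_\chi(\dim V_\chi+\eta')\,h_{L_\chi}+O(1)
\end{align*}
outside a small set. Exactly $\dim V_\chi$ of the monomials $x^b$,
$b\in\Omega$, have degree $\chi$, and for each of them
$h_{L_\chi}=\sum b_ih_{D_i}+O(1)$. As $0\leq m_{D_i}\leq h_{D_i}$, the result
follows when $\eta'$ is small enough.
\end{proof}

\section{Separating the orders of growth}\label{s_growth}

\begin{theorem}\label{t_ring}
If $\epsilon>0$ then there is a constant $C>0$ such that, outside a small set,
\[
\sum_{i=1}^q\frac{a_i\,m_{D_i}}{h_{D_i}+C}\leq\dim R+\epsilon
\leq n+r+\epsilon .
\]
\end{theorem}

\begin{corollary}\label{c_numerical}
If $H$ is ample and $\epsilon>0$ then there is a constant $C>0$ such that,
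outside a small set,
\[
\sum_{i=1}^q\frac{a_i\,m_{D_i}}{h_{D_i}+\epsilon h_H+C}\leq n+\rnum+\epsilon .
\]
If every $D_i$ is big then the term $\epsilon h_H$ may be omitted.
\end{corollary}

\begin{proof}[Proof of \eqref{t_ring}]
Write $m_i=m_{D_i}$ and $h_i=h_{D_i}$. There are only countably many instances
of \eqref{p_heights} in which $\eta$ and the $\sigma_i$ are rational. Let
$Z_1,Z_2,\dots$ be their exceptional sets. If the result is false then for
every positive integer $j$ there is a sample
$P_j\notin Z_1\cup\dots\cup Z_j$ such that
\[
\sum_{i=1}^q\frac{a_i\,m_i(P_j)}{h_i(P_j)+j}>\dim R+\epsilon.\tag{$**$}
\]
Each rational instance of \eqref{p_heights} holds at $P_j$ for all large $j$.

Passing to a subsequence, we may assume that each $h_i(P_j)$ is either bounded
or tends to infinity. The terms of $(**)$ of the first kind tend to zero, since
$m_i\leq h_i$. For the indices of the second kind we may assume that every
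ratio $h_i(P_j)/h_{i'}(P_j)$ converges in $[0,\infty]$. Partition these indices
into sets $I_1,\dots,I_s$, so that the limit is finite and positive when $i$
and $i'$ belong to the same set, and is zero when $i$ belongs to a later set
than $i'$. Put $J_l=I_l\cup\dots\cup I_s$ and $J_{s+1}=\emptyset$. We claim
that
\[
\limsup_{j\to\infty}\sum_{i\in I_l}\frac{a_i\,m_i(P_j)}{h_i(P_j)}
\leq\dim R_{J_l}-\dim R_{J_{l+1}} .
\]
The right hand sides add up to $\dim R_{J_1}\leq\dim R$, so the claim
contradicts $(**)$.

Fix $l$ and let $\beta=\dim R_{J_l}-\dim R_{J_{l+1}}$. Let
$\Lambda_j=\sum_{i\in I_l}h_i(P_j)$, which tends to infinity. Then
$h_i(P_j)/\Lambda_j$ tends to a number $d_i>0$ if $i\in I_l$, and to zero if
$i\in J_{l+1}$. Let $0<\epsilon'<1/2$. Apply \eqref{p_monomials} with $I=I_l$,
$I'=J_{l+1}$ and $\epsilon'$, to get $G$ and $\Omega$. Choose rational numbers
\[
(1-2\epsilon')\frac{Ga_i}{d_i}\leq\sigma_i\leq(1-\epsilon')\frac{Ga_i}{d_i}
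\]
for $i\in I_l$, and put $\sigma_i=0$ for $i\in J_{l+1}$. By (2) of
\eqref{p_monomials} we may apply \eqref{p_heights}, with $J=J_l$ and any
rational $\eta>0$. Evaluate at $P_j$ and divide by $\Lambda_j$. By (1) of
\eqref{p_monomials},
\[
\limsup_{j\to\infty}\sum_{i\in I_l}\frac{\sigma_i\,m_i(P_j)}{\Lambda_j}
\leq\sum_{b\in\Omega}d\cdot b+\eta\leq(\beta+\epsilon')\,G+\eta .
\]
Let $\eta$ tend to zero and divide by $G$. As $h_i(P_j)/(d_i\Lambda_j)$ tends
to one, we get
\[
(1-2\epsilon')\limsup_{j\to\infty}\sum_{i\in I_l}
\frac{a_i\,m_i(P_j)}{h_i(P_j)}\leq\beta+\epsilon' .
\]
The claim follows on letting $\epsilon'$ tend to zero.
\end{proof}

\begin{proof}[Proof of \eqref{c_numerical}]
We perturb the divisors so that their rank is at most $\rnum$. Let $\bar\Gamma$
be $\Gamma$ modulo numerical equivalence, a free group of rank $\rnum$. Choose
a splitting $\bar\Gamma\to\Gamma$ and let $\chi'_i$ be the image of the
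numerical class of $D_i$. Then $\chi_i'-\chi_i$ is numerically trivial.

By Fujita vanishing and Castelnuovo--Mumford regularity
\cite[1.4.35, 1.8.5]{Lazarsfeld}, there is an ample class $H_0$ whose sum with
any nef class is base point free. Let $\ell_i=D_i\cdot H_0^{n-1}$, a positive
integer. Choose an integer $c$ such that every $cH-\ell_iH_0$ is ample, and
then an integer $M\geq c/\epsilon$.

The class $\ell_iH_0+M(\chi'_i-\chi_i)$ is ample and base point free. So we may
choose effective divisors $E_1,\dots,E_q$ in these classes, one after another,
such that $E_i$ contains no irreducible component of any intersection of some
of $D_1,\dots,D_q,E_1,\dots,E_{i-1}$. Put
\[
D_i'=MD_i+E_i .
\]
The class of $D'_i$ is $M\chi'_i+\ell_iH_0$. This is the image of the numerical
class of $D_i$ under a homomorphism $\bar\Gamma\to\Pic(X)$, so the divisors
$D'_i$ have rank at most $\rnum$.

Let $Z\subset X$ be an irreducible closed subset. Let $I$ be the set of $i$
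with $Z\subset D_i$, and let $I'$ be the set of the remaining $i$ with
$Z\subset E_i$. Intersecting with the $E_i$, $i\in I'$, in order, we see that
$\codim Z\geq\codim Z_0+\#I'$ for some component $Z_0$ of
$\bigcap_{i\in I}D_i$, where $Z_0=X$ if $I$ is empty. As every $a_i\leq1$, it
follows that $\codim Z\geq\sum_{i\in I\cup I'}a_i$. Thus the $D'_i$ are in
general position with the same weights.

We use the Weil function $M\lambda_{D_i}+\lambda_{E_i}$ for $D_i'$. As $cH-E_i$
is ample,
\[
m_{D'_i}\geq Mm_{D_i}\qquad\text{and}\qquad
h_{D'_i}\leq M(h_{D_i}+\epsilon h_H)+O(1).
\]
The first statement now follows from \eqref{t_ring}, applied to the $D'_i$.

If every $D_i$ is big then there is a positive integer $c'$ such that every
$c'D_i-H$ is linearly equivalent to an effective divisor. So
$h_H\leq c'h_{D_i}+O(1)$ outside a small set. The first statement, with
$\epsilon'$ in place of $\epsilon$, gives
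\[
\sum_{i=1}^q\frac{a_i\,m_{D_i}}{h_{D_i}+C'}
\leq(1+c'\epsilon')(n+\rnum+\epsilon')
\]
outside a small set, for some $C'>0$. It remains to take $\epsilon'$ small.
\end{proof}

\section{A toric example}\label{s_example}

We show that the constant $n+r$ is attained in both settings. Let $X$ be a
smooth projective toric variety of dimension $n$ over $\mathbb Q$, with split
torus $\mathbb T$. Let $u_1,\dots,u_q\in\mathbb Z^n$ be the primitive
generators of the rays of its fan, and let $D_1,\dots,D_q$ be the corresponding
divisors. They are in general position and they generate $\Pic(X)$, which has
rank $r=q-n$.

For $P\in\mathbb T(k_v)$ let $\trop_v(P)\in\mathbb R^n$ be the vector with
coordinates $-\log|P_1|_v,\dots,-\log|P_n|_v$. Let $\psi_i$ be the function on
$\mathbb R^n$ which is linear on every cone of the fan, is one at $u_i$, and is
zero at the other generators. It is non-negative and Lipschitz, and we take
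$\psi_i\circ\trop_v$ as the Weil function of $D_i$.

\begin{proposition}\label{p_toric}\
\begin{enumerate}
\item There is a Zariski dense entire curve $f$ in $X(\mathbb C)$ such that
$\delta_f(D_i)=1$ for every $i$.
\item There is a finite set $S$ of places of $\mathbb Q$ such that, for every
$M$, the points $P\in\mathbb T(\mathbb Q)$ with $m_S(P,D_i)=h_{D_i}(P)\geq M$
for every $i$ are Zariski dense.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\zeta=\exp(2\pi\sqrt{-1}/q)$ and define
$f\colon\mathbb C\to\mathbb T(\mathbb C)$ by
\[
f(z)=\exp\Bigl(-\sum_{l=1}^qe^{\zeta^lz}\,u_l\Bigr).
\]
The $u_l$ span $\mathbb R^n$, and the functions $1$ and $e^{\zeta^lz}$ are
linearly independent. So every non-trivial character of $\mathbb T$ pulls back
to a non-constant function. By Borel's theorem, nowhere vanishing entire
functions, no two of which are proportional, are linearly independent. Hence
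$f$ is Zariski dense.

As $f$ omits $D_i$, it suffices to show that $m_f(t,D_i)$ tends to infinity. We
have $\trop(f(z))=\sum\operatorname{Re}(e^{\zeta^lz})\,u_l$. Let
$z=\zeta^{-i}te^{\sqrt{-1}\theta}$, where $|\theta|\leq1/t$. The coefficient of
$u_i$ is at least $e^{t-1}\cos1$, and the other coefficients have absolute
value at most $e^{t\cos(2\pi/q)+1}$. Hence $m_f(t,D_i)\geq ce^t/t$ for some
$c>0$ and all large $t$. This proves (1).

Let $S$ consist of the real place and $q$ distinct primes $p_1,\dots,p_q$.
Regard $u_l$ as a one-parameter subgroup of $\mathbb T$, and consider the
points
\[
P=\prod_{l=1}^qu_l(p_l^{\,j_l}),\qquad j_l\in\mathbb N,\quad j_l\log p_l\geq M .
\]
They are Zariski dense, as the $u_l$ define a surjection
$\mathbb G_m^q\to\mathbb T$. We have $\trop_v(P)=0$ for $v\notin S$ and
$\trop_{p_i}(P)=(j_i\log p_i)\,u_i$. This proves (2).
\end{proof}

\section{Proofs}

\begin{proof}[Proof of \eqref{t_smt} and \eqref{t_arithmetic}]
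These are the analytic and the arithmetic cases of \eqref{t_ring} and
\eqref{c_numerical}. We take the larger of the two constants.
\end{proof}

\begin{proof}[Proof of \eqref{t_defect}]
For every $C>0$ we have
\[
\delta_f(D_i)\leq\liminf_{t\to\infty}\frac{m_f(t,D_i)}{T_f(t,D_i)+C}.
\]
Let $t$ tend to infinity outside the exceptional set of \eqref{t_ring}. This
gives $\sum a_i\delta_f(D_i)\leq n+r+\epsilon$ for every $\epsilon>0$. If every
$D_i$ is big we use the last statement of \eqref{c_numerical} instead.
\end{proof}

\begin{proof}[Proof of \eqref{c_lc}]
We use \cite[18.22]{Kollar}: if $(Y,\sum b_iB_i)$ is log canonical at a point
which lies on every $B_i$, and $K_Y$ and the $B_i$ are $\mathbb Q$-Cartier,
then $\sum b_i\leq\dim Y$.

Let $Z\subsetneq X$ be an irreducible closed subset. Discard the $D_i$ which do
not contain $Z$, and cut $X$ by $\dim Z$ general very ample divisors. The
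result is a log canonical pair of dimension $\codim Z$ which meets $Z$. Hence
$\sum_{Z\subset D_i}a_i\leq\codim Z$. Thus Cartier multiples of the $D_i$ are
in general position with weights $a_i$, and \eqref{t_defect} applies.
\end{proof}

\begin{proof}[Proof of \eqref{c_integral}]
Choose $\epsilon>0$ such that $q(1-\gamma)>n+\rnum+\epsilon$. Let $C$ be given
by the last statement of \eqref{c_numerical}, and choose $M>0$ such that
\[
q(1-\gamma)\frac{M}{M+C}>n+\rnum+\epsilon .
\]
The points in question satisfy $m_S(P,D_i)\geq(1-\gamma)h_{D_i}(P)$. So those
with $h_{D_i}(P)\geq M$ for every $i$ lie in the exceptional set of
\eqref{c_numerical}. As $D_i$ is big, the points with $h_{D_i}(P)<M$ are not
Zariski dense, by Northcott's theorem.
\end{proof}

\end{document}
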